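\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[all]{xy}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gys}{gys}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\rmq}{\medskip\noindent\textbf{Remark:} }
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}_{\lambda}}
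\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\Hb}{\overline{\mathcal{H}}_{\lambda}}
\newcommand{\Grb}{\overline{\Gr}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ab}{\mathbb{A}}
\newcommand{\pH}{{}^{p}H}
\newcommand{\pD}{{}^{p}D}

\begin{document}
\title{Perversity and impurity on the Hitchin--Frenkel--Ng\^o stack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{center}\textbf{Abstract:}\end{center}
Frenkel and Ng\^o conjectured that the intersection complex of the Hecke stack restricts to a pure perverse sheaf on the diagonal of $\Bun_G$. Bouthier and Wang proved this over open subsets of the generically regular semisimple locus. For large coweights, we compute the restriction on the whole stack: it is the perverse cohomology in degree zero of the shifted constant sheaf. It is therefore perverse, and it agrees with the intersection complex outside a closed substack whose codimension grows linearly with the coweight. We then show that the purity half of the conjecture is false. Purity holds on the generically regular semisimple locus for all large coweights only in genus zero, and on the anisotropic locus only in genus at most one.
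\bigskip

\section*{Introduction}

Ng\^o's proof of the fundamental lemma \cite{N} starts from the smoothness of a large part of the Hitchin stack, which makes the decomposition theorem available. The analogous stack for groups, introduced by Frenkel and Ng\^o \cite{FN}, is singular, and orbital integrals are computed by a complex coming from the Hecke stack. The subject of this article is whether that complex is perverse and pure.
\medskip

Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$. In this introduction $G$ is split and simple, of rank $r$, with highest root $\theta$. The characteristic of $k$ does not divide the order of the Weyl group $W$. Let $\la=\sum_x\la_x[x]$ be a divisor with dominant coweights as coefficients. The Hecke stack $\Hb$ classifies modifications of $G$-torsors bounded by $\la$, and $\Mb$ is defined by the cartesian square
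$$\xymatrix{\Mb\ar[d]\ar[r]^{\Delta}&\Hb\ar[d]\\ \Bun_G\ar[r]^-{\Delta}&\Bun_G\times\Bun_G.}$$
Its points are pairs $(E,\phi)$, where $\phi$ is a meromorphic automorphism of $E$ with poles bounded by $\la$. With $d=\dim\Bun_G$, we put
$$\cK_\la:=\Delta^*[-d]\,IC_{\Hb}.$$
The conjecture of Frenkel and Ng\^o \cite[\S4]{FN}, in the form considered in \cite{Bo}, says that $\cK_\la$ is a pure perverse sheaf.

Let $\Mb^{\heartsuit}$ be the locus where $\phi$ is generically regular semisimple. Bouthier \cite[Th.~1]{Bo} proved equidimensionality and the equality $\cK_\la=IC$ on an open substack $\Mb^{\flat}\subset\Mb^{\heartsuit}$, defined by bounding the discriminant. His theorem applies to quasi-split groups with simply connected derived group and no factor of type $A_{2n}$. Wang \cite[\S6.10]{Wa} developed the deformation theory of these pairs, with moving divisors. He obtained the equality on a much larger open subset of the generically regular semisimple locus, large enough to prove the spherical fundamental lemma. Both authors show that a morphism to a local model is smooth.

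Our first theorem needs no restriction to an open subset. Let $\eps=2$ in type $C_r$ (including $A_1$ and $B_2$), let $\eps=1$ otherwise, and set
\begin{equation}\label{defb}
|\la|=\sum_x\langle\theta,\la_x\rangle,\qquad
\kappa=\max\big((g-1)\dim G,\ gr\big),\qquad
b(\la)=\frac{|\la|-g}{2\eps}-\kappa .
\end{equation}

\begin{thm}\label{A}
Suppose that $b(\la)>1$. The whole stack $\Mb$ is normal, Cohen--Macaulay and equidimensional of dimension $n=\sum_x\langle2\rho,\la_x\rangle$, and
$$\Delta^*[-d]\,IC_{\Hb}\;\cong\;\pH^0\big(\Ql[n]\big).$$
In particular $\cK_\la$ is perverse. Its largest semisimple quotient is $IC_{\Mb}$, and $\cK_\la\to IC_{\Mb}$ is an isomorphism outside a closed substack of codimension at least $b(\la)$.
\end{thm}

Theorem \ref{main} gives the statement for every quasi-split reductive group, with no condition on the derived group or on the type. The open substack on which we get the intersection complex is the largest one on which the morphism to the local model is smooth. A lower bound on $|\la|$ is necessary for perversity. In simply laced types of rank at least two, ours is optimal up to a factor $2$ and the term $g$ (see the end of Section \ref{statement}).

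One would like to remove the exceptional locus, at least over the anisotropic part. This is impossible in general. Say that $\cK_\la$ is \emph{impure at} $m$ if $m$ lies in the support of the kernel of $\cK_\la\to IC_{\Mb}$. Then $\cK_\la$ is not semisimple on any smooth neighbourhood of $m$. By \cite[5.3.8]{BBD}, it cannot be pure there for any model over a finite field. A point of $\Mb^\heartsuit$ is \emph{anisotropic} if the connected centralizer of $\phi$ is an anisotropic torus over $k(X)$.

\begin{thm}\label{B}
Suppose that $b(\la)>1$.
\begin{enumerate}
\item If $g=0$, then $\cK_\la=IC$ on $\Mb^\heartsuit$. If $g=1$, this equality holds near every anisotropic point.
\item If $g\geq1$ and all the $\la_x$ lie in the coroot lattice, then $\cK_\la$ is impure at some point of $\Mb^\heartsuit$.
\item If $g\geq2$, there is a divisor $\mu$, independent of $\la$, such that $\cK_\la$ is impure at an anisotropic point whenever $\la\geq\mu$. For $k=\overline{\mathbb F}_p$, one can take $\mu$ supported at any prescribed point of $X$.
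\end{enumerate}
\end{thm}

Thus, over $\overline{\mathbb F}_p$, for $G$ simply connected and $g\geq2$, purity fails on the anisotropic locus for all but finitely many $\la$ supported on a given finite set.

In the original formulation \cite{FN} the divisor moves in the symmetric power $X^{(e)}$. The Hecke stack then carries a perverse sheaf $\cK_{e,\varrho}$, attached to a nontrivial irreducible representation $\varrho$ of the dual group. Moving the divisor does not restore purity.

\begin{thm}\label{C}
If $e\geq2\eps\kappa+g$, then $\Delta^*[-d]\cK_{e,\varrho}$ is perverse on the whole stack. For all large $e$ it is not pure
\begin{enumerate}
\item on the generically regular semisimple locus, if $g\geq1$ and $\varrho$ has the weight zero (for instance if $G$ is simply connected);
\item on the anisotropic locus, if $G=PGL_n$, $g\geq2$ and $\varrho$ has the weight zero;
\item on the anisotropic locus, if $G=SL_2$, $\varrho$ is the adjoint representation and $X$ is hyperelliptic of genus $g\geq3$.
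\end{enumerate}
\end{thm}

We do not determine the exact support of the kernel of $\cK_\la\to IC_{\Mb}$. Nor do we decide purity on $\mathbb P^1$ outside $\Mb^\heartsuit$.
\medskip

The article is organized as follows. Section \ref{reminders} collects facts on affine Schubert varieties. In Section \ref{hecke} we write local equations for $\Mb$ and introduce the transversal locus. On $\Mb^\heartsuit$, the resulting smoothness criterion is essentially Wang's \cite{Wa}, which follows Biswas--Ramanan \cite{BR} and Ng\^o \cite[\S4.14]{N}. We claim no novelty for it, nor for Theorem \ref{B}(1), which is a direct consequence. In Section \ref{statement} we reduce Theorem \ref{A} to a bound for the dimension of the non-transversal locus. This bound, proved in Section \ref{estimate}, is uniform in the underlying torsor, however unstable. Section \ref{obstruction} derives an obstruction to purity from Braden's theorem \cite{Br} and proves Theorem \ref{B}. Section \ref{moving} treats moving divisors. The appendix proves, in the generality that we need, an estimate of Beilinson and Drinfeld.

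\section{Reminders on the affine Grassmannian}\label{reminders}

Let $\bG$ be a connected reductive group over $k$, with maximal torus $\bT$ and opposite maximal unipotent subgroups $U^\pm$. Throughout, the characteristic does not divide $|W|$, the prime $\ell$ is invertible in $k$, and Tate twists are omitted. We call $\bG$ \emph{simple} if it is semisimple with irreducible root system. In that case $\kg$ is an irreducible representation. It carries a nondegenerate symmetric form invariant under all automorphisms, by which we identify $\kg$ with $\kg^*$. The number $\eps$ is the maximum of $\langle\theta,\check\alpha_i\rangle$ over the simple coroots.

Put $\co=k[[\pi]]$, $F=k((\pi))$ and $K=\bG(\co)$. Let $\Gr_\la=K\pi^\la K/K$, let $IC_\la$ be the intersection complex of its reduced closure $\Grb_\la$, and let $\Sigma^\pm_\nu=U^\pm(F)\pi^\nu K/K$. We use the following results.

\begin{enumerate}
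\item[(a)] The variety $\Grb_\la$ is normal and Cohen--Macaulay of dimension $\langle2\rho,\la\rangle$. It is unchanged by a central isogeny of degree prime to the characteristic \cite{Fa,PR}.
\item[(b)] The orbit $\Sigma_\nu^\pm$ meets $\Grb_\la$ if and only if $\pi^\nu\in\Grb_\la$. In that case $\la-\nu$ is a sum of positive coroots, $\dim(\Sigma^+_\nu\cap\Grb_\la)=\langle\rho,\la+\nu\rangle$, and $H^*_c(\Sigma_\nu^\pm,IC_\la)\neq0$ \cite{MV,NP}.
\item[(c)] For dominant $\mu\leq\la$, the stalk of $IC_\la$ at $\pi^\mu$ lives in the degrees $-\langle2\rho,\mu\rangle-2i$, $i\geq0$. Its dimension in that degree is
$$\sum_{w\in W}(-1)^{l(w)}\,p_i\big(w(\la+\check\rho)-\mu-\check\rho\big),$$
where $p_i(\nu)$ counts the ways of writing $\nu$ as a sum of $i$ positive coroots \cite{Lu,Ka}.
\end{enumerate}

\begin{lem}\label{stalk}
Let $\bG$ be simple and $\mu\leq\la$. The stalk of $IC_\la$ at $\pi^\mu$ lives in degrees at most $-\langle2\rho,\mu\rangle-\frac23\langle\theta,\la-\mu\rangle$. If $\mu\neq\la$, these degrees are also at most $-\langle2\rho,\mu\rangle-2$.
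\end{lem}
\begin{proof}
If the index $i$ occurs in (c), then $w(\la+\check\rho)=\mu+\check\rho+\check\beta_1+\dots+\check\beta_i$ for some $w$ and some coroots $\check\beta_j$. Pairing with $w\theta$ gives
$$\langle\theta,\la+\check\rho\rangle\leq\langle w\theta,\mu+\check\rho\rangle+3i\leq\langle\theta,\mu+\check\rho\rangle+3i .$$
If $i=0$, the equality forces $\mu=\la$.
\end{proof}

\section{The Hecke stack and its diagonal}\label{hecke}

\subsection{Definitions}
Let $G$ be a quasi-split reductive group scheme on $X$, split by a finite \'etale cover, and let $\Omega$ be the canonical bundle of $X$. The group $G$ splits on the formal disc at each point $x$. Let $\la=\sum_{x\in S}\la_x[x]$, where $S$ is finite and $\la_x$ is a dominant coweight of the fibre $G_x$, possibly zero. We write $\langle2\rho,\la\rangle=\sum_x\langle2\rho,\la_x\rangle$ and $Y=\prod_{x\in S}\Grb_{\la_x}$. (In \cite{Bo} one takes a union over Galois conjugates of $\la_x$. The intersection complex of that union is a direct sum of those considered here.)

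The stack $\Hb$ is the fibration over $\Bun_G$ with fibre $Y$. The stack $\Mb$ classifies pairs $(E,\phi)$, where $E$ is a $G$-torsor and $\phi\in\Aut(E|_{X-S})$, such that the local expressions of $\phi$ satisfy $(\phi_xK_x)_{x}\in Y$. It is stratified by the substacks $\cm_\mu$, $\mu\leq\la$, on which $\phi_xK_x\in\Gr_{\mu_x}$ for all $x$.

Choose a sufficiently large divisor $N$ with support $S$, so that $\prod_xK_x$ acts on $Y$ through the group of $N$-jets. Let $\Mt\to\Mb$ be the torsor of trivializations of $E$ along $N$. We get the morphism to the local model
$$\ev:\Mt\to Y,\qquad (E,\phi)\mapsto(\phi_xK_x)_{x\in S}.$$
We let $\cK_\la$ be the shift of $\Delta^*IC_{\Hb}$ whose pullback to $\Mt$ is $\ev^*IC_Y$, shifted further by the integer $z=\dim\Bun_{G_{ab}}+\dim H^0(X,G_{ab})$. Here $G_{ab}=G/G_{der}$. For semisimple $G$ we have $z=0$, and $\cK_\la$ is the complex of the introduction.

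\subsection{The transversal locus}
Let $\kg_E$ be the vector bundle attached to $E$ and to the Lie algebra of $G_{der}$.

\begin{defi}
For $m=(E,\phi)$, put
$$\Ob(m)=\{\xi\in H^0(X,\kg_E\otimes\Omega)\mid\Ad(\phi)\xi=\xi\}.$$
The \emph{transversal locus} $\Mb^{tr}$ is the open substack on which $\Ob(m)=0$. We put $\cm_\mu^{tr}=\cm_\mu\cap\Mb^{tr}$.
\end{defi}

In the rest of this section $G$ has simple fibres. Write an infinitesimal variation of $\phi$ as $\phi(1+v)$. The deformations of a point of $\Mt$ inside its fibre over $Y$ are then governed by the complex, in degrees $0$ and $1$,
\begin{equation}\label{cx}
\mathcal C=\big[\kg_E(-N)\xrightarrow{\ 1-\Ad(\phi)^{-1}\ }\kg_E\big].
\end{equation}
The tangent space of the fibre is $\mathbb H^1(\mathcal C)$. By Serre duality, $\mathbb H^2(\mathcal C)$ is dual to $\Ob(m)$.

\begin{prop}\label{chart}
Near any point $m$, the stack $\Mt$ has a smooth chart $M$ of the following form. There are a smooth morphism $V\to Y$ and a morphism $f:V\to\ab^c$ such that $M=f^{-1}(0)$ as a $Y$-scheme, and:
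\begin{enumerate}
\item $\dim V-c=\langle2\rho,\la\rangle+\delta$, where $\delta$ is the relative dimension of $M\to\Mb$;
\item at every point of $M$, the cokernel of $df:T(V/Y)\to k^c$ is dual to $\Ob$.
\end{enumerate}
One can arrange that $c=\dim\Ob(m)$, and then $T_m(M/Y)=T_m(V/Y)$.
\end{prop}
\begin{proof}
Adding a level structure turns $\Hb$ into $\Bun_{G,N}\times Y$. Let $C\to\Bun_G^2$ be a smooth chart. Its restriction $C'$ to the diagonal is a smooth scheme. Let $Q$ be a smooth chart of $(\Bun_{G,N}\times Y)\times_{\Bun_G^2}C$, so that $Q\to Y$ is smooth. Take $V=Q\times C'$ and $M=Q\times_CC'$. After shrinking, \'etale coordinates on $C$ give $c=\dim C$ equations for $M$ in $V$, and (1) is a dimension count.

The cokernel in (2) is that of $T(Q/Y)\oplus TC'\to TC$. This is the cokernel of the difference $H^1(\kg_E(-N))\to H^1(\kg_E)$ of the differentials of the two projections to $\Bun_G$, that is, $\mathbb H^2(\mathcal C)$. For the last assertion, replace $V$ by the zero locus of a maximal set of equations whose relative differentials at $m$ are independent.
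\end{proof}

Let $i:M\to V$ be the inclusion. Let $\cP$ be the pullback of $IC_Y$ to $V$, shifted so as to be perverse. Then
\begin{equation}\label{KP}
\cK_\la|_M[\delta]=i^*\cP[-c].
\end{equation}

\begin{cor}\label{easy}
For every $\la$, each irreducible component of $\Mb$ has dimension at least $\langle2\rho,\la\rangle$, and $\cK_\la\in\pD^{\geq0}$. Over $\Mb^{tr}$ the morphism $\ev$ is smooth, each $\cm_\mu^{tr}$ is smooth of pure dimension $\langle2\rho,\mu\rangle$ (or empty), and $\cK_\la=IC$.
\end{cor}
\begin{proof}
Restriction to the zero locus of one function has perverse amplitude $[-1,0]$ \cite[4.1.10]{BBD}, so $i^*\cP[-c]\in\pD^{\geq0}$. At a transversal point one can take $c=0$. The remaining assertions follow from Proposition \ref{chart}(1).
\end{proof}

\section{Statement of the main theorem}\label{statement}

For general $G$, write $G_{ad}=\prod_j\Res_{X_j/X}G_j$. Here $X_j\to X$ is a connected finite \'etale cover and $G_j$ has simple fibres. The divisor $\la$ induces a divisor $\la^{(j)}$ on $X_j$. We put $b(\la)=\min_jb(\la^{(j)})$, each term being computed by \eqref{defb} on $X_j$. We also put $n=\langle2\rho,\la\rangle+z$.

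\begin{thm}\label{main}
Let $G$ be any quasi-split reductive group scheme as in Section \ref{hecke}.
\begin{enumerate}
\item For every $\la$, the stack $\Mb^{tr}$ is equidimensional of dimension $n$, and $\cK_\la=IC$ on it.
\item If $b(\la)\geq0$, then $\cK_\la$ is perverse on $\Mb$.
\item If $b(\la)>1$, then $\Mb$ is Cohen--Macaulay and equidimensional of dimension $n$. The complement of $\Mb^{tr}$ has codimension at least $b(\la)$. We have $\cK_\la\cong\pH^0(\Ql[n])$, and the largest semisimple quotient of this sheaf is $IC_{\Mb}$.
\item Suppose that $b(\la)>1$ and that the group scheme $H^0(X,G_{ab})$ is reduced, for instance that $G$ is split or semisimple. Then $\Mb$ is normal, and $\Mb^{tr}$ is exactly the locus over which $\ev$ is smooth.
\end{enumerate}
\end{thm}

The stacks are allowed to be empty. The theorem rests on the following estimate, proved in Section \ref{estimate}.

\begin{prop}\label{key}
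If $G$ has simple fibres, then for every $\mu$,
$$\dim(\cm_\mu-\cm_\mu^{tr})\leq\langle2\rho,\mu\rangle-b(\mu).$$
\end{prop}

\begin{lem}\label{deduce}
For $G$ with simple fibres, Proposition \ref{key} implies Theorem \ref{main}. It also implies that $\cK_\la\in\pD^{\leq\max(0,-b(\la))}$ for every $\la$.
\end{lem}
\begin{proof}
Part (1) is in Corollary \ref{easy}. Let $\mathcal Z=\Mb-\Mb^{tr}$. For $\mu\leq\la$ put $t=|\la|-|\mu|\geq0$. Then $b(\mu)\geq b(\la)-t/2$. Since $\eps\leq2$, we also have $\langle2\rho,\la-\mu\rangle\geq t$. Proposition \ref{key} therefore gives
\begin{equation}\label{dimZ}
\dim(\mathcal Z\cap\cm_\mu)\leq\langle2\rho,\mu\rangle-b(\la)+t/2\leq n-b(\la).
\end{equation}
By Lemma \ref{stalk} and the K\"unneth formula, $\cK_\la|_{\cm_\mu}$ lives in degrees at most $-\langle2\rho,\mu\rangle-2t/3$. Adding this to the first inequality of \eqref{dimZ}, we obtain
\begin{equation}\label{amp}
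\dim\big(\mathcal Z\cap\supp\mathcal H^a(\cK_\la)\big)\leq-a-b(\la)\qquad\text{for all }a.
\end{equation}
Together with Corollary \ref{easy}, this proves the amplitude bound and (2).

Now let $b(\la)>1$. Every component has dimension at least $n$, so by \eqref{dimZ} it meets $\Mb^{tr}$ and has dimension $n$. In Proposition \ref{chart}, $M$ is thus a complete intersection in the Cohen--Macaulay scheme $V$, hence is Cohen--Macaulay. The smooth open substack $j:\cm_\la^{tr}\hookrightarrow\Mb$ has a complement $\mathcal Z'$ of codimension at least two, so $\Mb$ is normal.

The restriction $\cK_\la|_{\mathcal Z'}$ lies in $\pD^{\leq-2}$. On $\mathcal Z$ this is \eqref{amp}, and on $\cm_\mu^{tr}$ with $\mu\neq\la$ it is the last assertion of Lemma \ref{stalk}. The restriction $\Ql[n]|_{\mathcal Z'}$ lies in $\pD^{\leq-2}$ for dimension reasons. The excision triangles of these two complexes give
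$$\cK_\la\cong\pH^0\big(j_!\Ql[n]\big)\cong\pH^0\big(\Ql[n]\big).$$
The middle term has no nonzero quotient supported on $\mathcal Z'$, so its largest semisimple quotient is $j_{!*}\Ql[n]=IC_{\Mb}$.

Finally, suppose that $M\to Y$ is smooth at $m$. Then $\dim_mM=\dim Y+\dim T_m(M/Y)=\dim V-c+\dim\Ob(m)$. As $\dim_mM=\dim V-c$, we get $\Ob(m)=0$.
\end{proof}

\rmq In \cite{Bo} the factor of $Y$ at an auxiliary point $t$ is dropped, $\phi$ being exactly of type $\la_t$ there. Modulo the jet group, that factor is the classifying stack of a smooth group, so dropping it does not affect smoothness. Under the hypotheses of (4), $\Mb^{tr}$ therefore contains $\Mb^\flat$.

\rmq Let $G$ be split, simple and simply laced, and let $g\geq2$. Take $\la=\check\theta\cdot D$ with $D$ a reduced divisor, so that $|\la|=2\deg D$. By (c), $IC_{\check\theta}$ has cohomology in degree $-2$ at the base point. Hence $\cK_\la$ has cohomology in degree $-|\la|$ along the substack $\{\phi=1\}\cong\Bun_G$, which has dimension $\kappa$. So perversity forces $|\la|\geq\kappa$. In rank at least two, Theorem \ref{main}(2) gives perversity as soon as $|\la|\geq2\kappa+g$.

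\section{The dimension estimate}\label{estimate}

Until \S\ref{reductive}, $G$ has simple fibres. We bound the non-transversal locus in each fibre of $\cm_\mu\to\Bun_G$ in two ways. One bound is good when few Higgs fields survive the modification, and the other when many do.

\subsection{A local lemma}

\begin{lem}\label{local}
Let $\xi\in\kg(\co)$ vanish to order exactly $v$. The locus of $\gamma K\in\Gr_\mu$ such that $\Ad(\gamma)^{-1}\xi\in\kg(\co)$ has codimension at least $(\langle\theta,\mu\rangle-v)/\eps$.
\end{lem}
\begin{proof}
For $\zeta\in\kg(\co)$, let $Z_\zeta$ be the closed subset of $\Grb_\mu$ on which $\pi^v\Ad(\gamma)^{-1}\zeta\in\kg(\co)$. It depends only on a finite jet of $\zeta$. Since $\Grb_\mu$ is proper, $\dim Z_\zeta$ is upper semicontinuous in $\zeta$. It is invariant under $\bG$, under scalars and under loop rotation.

Loop rotation degenerates $\pi^{-v}\xi$ to its nonzero constant term. The closure of any $\bG$-orbit in $\mathbb P(\kg)$ contains the highest root line $ke_\theta$. So it suffices to bound $\dim Z_{e_\theta}$.

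For $\gamma\in U^+(F)\pi^\nu$ we have $\Ad(\gamma)^{-1}e_\theta=\pi^{-\langle\theta,\nu\rangle}e_\theta$. Thus $Z_{e_\theta}$ is the union of the $\Sigma^+_\nu\cap\Grb_\mu$ with $\langle\theta,\nu\rangle\leq v$. By (b), such a piece has codimension
$$\langle\rho,\mu-\nu\rangle\geq\langle\theta,\mu-\nu\rangle/\eps\geq(\langle\theta,\mu\rangle-v)/\eps.\qedhere$$
\end{proof}

\subsection{Higgs fields that survive a modification}
Fix a $G$-torsor $E$ and trivialize it on the discs at the points of $S$. Put $h^a=\dim H^a(X,\kg_E)$ and $H=H^0(X,\kg_E\otimes\Omega)$, so that $\dim H=h^1$. For $y=(\gamma_xK_x)\in\Gr_\mu:=\prod_x\Gr_{\mu_x}$, let
$$H_y=\{\xi\in H\mid\Ad(\gamma_x)^{-1}\xi\text{ is regular at }x\text{ for all }x\in S\}.$$

\begin{lem}\label{survive}
Let $0\leq s<h^1$. The locus of $y\in\Gr_\mu$ such that $H_y$ has codimension at most $s$ in $H$ has codimension at least $(|\mu|-g)/\eps-s$.
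\end{lem}
\begin{proof}
For nonzero $\xi\in H$, let $D(\xi)$ be the part of its divisor of zeros supported on $S$. Only finitely many divisors $D$ arise in this way. Let $H(-D)\subset H$ be the subspace of sections vanishing on $D$.

If $D=D(\xi)$, then $H$ contains $H^0(\co_X(D))\,\xi$, and this subspace meets $H(-D)$ only in $k\xi$. By Riemann--Roch, $H(-D)$ has codimension at least $a_D:=\max(0,\deg D-g)$ in $H$.

Choose a general subspace $\Lambda\subset H$ of dimension $s+1$. For each $D$, the set of $[\xi]\in\mathbb P(\Lambda)$ with $D(\xi)=D$ is empty or has dimension at most $s-a_D$. For such a $\xi$, Lemma \ref{local} shows that $\{y\mid\xi\in H_y\}$ has codimension at least $(|\mu|-\deg D)/\eps$. Hence $\{y\mid H_y\cap\Lambda\neq0\}$ has codimension at least
$$\min_D\Big(\frac{|\mu|-\deg D}{\eps}+a_D-s\Big)\geq\frac{|\mu|-g}{\eps}-s .$$
Every subspace of $H$ of codimension at most $s$ meets $\Lambda$ nontrivially, which proves the lemma.
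\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\Phi_E$ be the fibre of $\cm_\mu\to\Bun_G$ at $E$. It is the scheme of meromorphic automorphisms of $E$ of type $\mu$. For $\phi\in\Phi_E$, put $y=(\phi_xK_x)$, and let $s(\phi)$ be the codimension of $H_y$ in $H$. Since $\Ob(E,\phi)\subset H_y$, a non-transversal point has $s(\phi)<h^1$. Fix $s<h^1$, and let $\Phi_{E,s}$ be the locus where $s(\phi)=s$.

The tangent space of $\Phi_E$ at $\phi$ is $H^0(X,\kg_E+\Ad(\phi)\kg_E)$. This sheaf contains $\kg_E$ with colength $\langle2\rho,\mu\rangle$. Its $H^1$ is dual to $H^0\big((\kg_E\cap\Ad(\phi)\kg_E)\otimes\Omega\big)=H_y$. On $\Phi_{E,s}$ the tangent space therefore has dimension $(h^0-h^1)+\langle2\rho,\mu\rangle+(h^1-s)$, so
$$\dim\Phi_{E,s}\leq h^0+\langle2\rho,\mu\rangle-s .$$
On the other hand, the nonempty fibres of $\Phi_E\to\Gr_\mu$ are torsors under $\Aut(E)$, which has dimension at most $h^0$. By Lemma \ref{survive},
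$$\dim\Phi_{E,s}\leq h^0+\langle2\rho,\mu\rangle-\frac{|\mu|-g}{\eps}+s .$$
The average of these two bounds does not depend on $s$. So the non-transversal part of $\Phi_E$ has dimension at most
$$h^0+\langle2\rho,\mu\rangle-\frac{|\mu|-g}{2\eps}.$$
By Theorem \ref{verygood} in the appendix, the locus of $\Bun_G$ where $h^0$ takes a given value $a$ has dimension at most $\kappa-a$. Adding the two dimensions gives the proposition. \qed

\subsection{The reductive case}\label{reductive}
The isogeny $G\to G'=G_{ad}\times G_{ab}$ has degree prime to the characteristic, because the order of the centre of $G_{der}$ divides $|W|$. So $\Bun_G\to\Bun_{G'}$ is \'etale. By (a), the morphism of Hecke stacks is \'etale too, and hence so is
$$\Mb(G)\longrightarrow\cm_\la(G_{ab})\times\prod_j\overline{\cm}_{\la^{(j)}}(G_j).$$
The first factor is empty, or is the product of $\Bun_{G_{ab}}$ with a torsor under $H^0(X,G_{ab})$. It is Cohen--Macaulay of dimension $z$, its reduction is smooth, and it is smooth if $H^0(X,G_{ab})$ is reduced.

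The transversal locus is the preimage of the product of the transversal loci, and $\cK_\la$ is the pullback of $\Ql[z]\boxtimes(\boxtimes_j\cK_{\la^{(j)}})$. External products and \'etale pullbacks are perverse exact. Theorem \ref{main} for $G$ thus follows from Lemma \ref{deduce} for the $G_j$. This also proves Theorem \ref{A}. \qed

\section{The obstruction to purity}\label{obstruction}

From now on $G$ is split and simple.

\subsection{The Gysin morphism}
Let $V\to Y$ be smooth, let $f:V\to\ab^c$ be a morphism, and let $i:M=f^{-1}(0)\to V$ and $\cP$ be as in \eqref{KP}. The class of the origin of $\ab^c$ pulls back to a class $u\in H^{2c}_M(V,\Ql)$. Multiplication by $u$ defines
$$\gys:i^*\cP[-c]\to i^!\cP[c].$$
This is an isomorphism wherever $V\to Y\times\ab^c$ is smooth. Suppose that this smooth locus is dense in $M$ and that $i^*\cP[-c]\cong IC_M$. By duality $i^!\cP[c]\cong IC_M$ as well. Then $\gys$ is a generically invertible morphism between intersection complexes, hence an isomorphism.

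Let $y=(\pi^{\mu_x})_x\in Y$, with $\mu_x$ not necessarily dominant. Put $Y^\pm=Y\cap\prod_x\Sigma^\pm_{\mu_x}$. These are the attracting and repelling sets of the isolated fixed point $y$, for the action of $\mathbb G_m$ through $2\check\rho$.

\begin{lem}\label{gysin}
Let $m\in M$ lie over $y$. Assume that $c\geq1$, and that there are $Y$-morphisms $\sigma^\pm$ from the formal completions of $Y^\pm\times\ab^{a_\pm}$ at $(y,0)$ to $M$, centred at $m$, such that the images of $T_0\ab^{a_+}$ and $T_0\ab^{a_-}$ span $T_m(V/Y)$. Then $\gys$ is not an isomorphism on any neighbourhood of $m$.
\end{lem}
\begin{proof}
Restricting to linear subspaces, we may assume that $T_m(V/Y)=T_0\ab^{a_+}\oplus T_0\ab^{a_-}$. By Artin approximation \cite{Ar}, we may assume that the $\sigma^\pm$ are defined on \'etale neighbourhoods of $(y,0)$, with the same differentials. They are unramified there. After an \'etale localization of $V$ they become closed immersions $\iota_\pm:A_\pm\to V$, with $A_\pm\subset M$ smooth over $Y^\pm$.

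Near $m$, the subscheme $A_+$ is cut out in $V\times_YY^+$ by $a_-$ functions with independent relative differentials. Likewise $A_-$ is cut out in $V\times_YY^-$ by $a_+$ functions. Lift all these functions to $V$. They define a morphism
$$V\to Y\times\ab^{a_+}\times\ab^{a_-}$$
which is \'etale at $m$. Under it, $A_+$ and $A_-$ are the preimages of $Y^+\times\ab^{a_+}\times0$ and $Y^-\times0\times\ab^{a_-}$. These are the attracting and repelling sets of $(y,0,0)$, when $\mathbb G_m$ acts with weights $1$ and $-1$ on the two affine spaces.

Consider the composite
$$\beta:\iota_{+*}\iota_+^!\cP\to\cP\to\iota_{-*}\iota_-^*\cP .$$
By adjunction it corresponds to a morphism of complexes on the point $A_+\cap A_-=\{m\}$, namely the comparison between the two hyperbolic restrictions of $\cP$. Braden's theorem \cite[Th.~1]{Br} says that this comparison is an isomorphism for an equivariant complex. Its target is a shift of $H_c^*(Y^-,IC_Y)$, which is nonzero by (b). So $\beta$ is nonzero on every neighbourhood of $m$.

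Since $A_\pm\subset M$, the morphism $\beta$ factors through $\beta':i_*i^!\cP\to\cP\to i_*i^*\cP$. The composite of $\beta'$ with $i_*\gys[-c]$ is multiplication by the image of $u$ in $H^{2c}(M,\Ql)$. This class is pulled back from the point $0\in\ab^c$, so it vanishes because $c\geq1$. If $\gys$ were invertible near $m$, then $\beta'$ and $\beta$ would vanish there, a contradiction.
\end{proof}

\subsection{Toral points}

\begin{defi}
A point $(E,\phi)\in\Mb^\heartsuit$ is \emph{toral} if the group scheme $G_E$ of automorphisms of $E$ contains a maximal torus $T'$, defined over all of $X$, with $\phi\in T'(X-S)$.
\end{defi}

At such a point $\Ob=H^0(X,\kt'\otimes\Omega)$, where $\kt'=\mathrm{Lie}\,T'$. This bundle is self-dual, so
\begin{equation}\label{obtoral}
\dim\Ob=r(g-1)+h^0(X,\kt').
\end{equation}
Enlarge $S$, by points with $\la_x=0$, so that no root takes the value $1$ on $\phi$ outside $S$. Trivialize $E$ on the disc at each $x\in S$ so that $T'$ becomes $\bT$. Then $\phi_x\in\pi^{\mu_x}\bT(\co_x)$ for some $\mu_x$, and we obtain a point $m\in\Mt$ over $y=(\pi^{\mu_x})_x$.

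\begin{lem}\label{span}
Let $M\to\Mt$ be a smooth chart at $m$. There are formal $Y$-morphisms $\sigma^\pm$ from $Y^\pm\times\ab^{a_\pm}$ to $M$, centred at $m$, such that the images of the $T_0\ab^{a_\pm}$ span $T_m(M/Y)$.
\end{lem}
\begin{proof}
By base change along the smooth morphism $M\to\Mt$, it suffices to construct morphisms to $\Mt$ whose differentials span $\mathbb H^1(\mathcal C)$.

Write $\kg_E=\kt'\oplus\mathfrak r$, with $\mathfrak r$ the sum of the root spaces. The complex \eqref{cx} splits accordingly. Its differential is zero on $\kt'(-N)$. On $\mathfrak r(-N)$ it is injective, with cokernel $\mathcal Q$ supported on $S$. Thus
$$\mathbb H^1(\mathcal C)=H^1(\kt'(-N))\oplus H^0(\kt')\oplus H^0(\mathcal Q).$$
The first two summands form the tangent space of $\Bun_{T',N}\times H^0(X,T')$. This stack is smooth, because $T'$ is split by a cover of degree prime to the characteristic. Let $B_0$ be a smooth formal chart of it at the trivial object. Over $B_0$, trivialize the universal $T'$-torsor on the discs, compatibly with its level structure.

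Let $R$ be a local artinian $k$-algebra. An $R$-point $(\mathcal T,t)$ of $B_0$ gives the deformation $(\mathcal T\times^{T'}E,\,t\phi)$ of $m$. Its local expressions are elements $\gamma_x\in\pi^{\mu_x}\bT(R[[\pi]])$. For every root $\alpha$, the element $1-\alpha(\gamma_x)^{-1}$ is invertible in $R((\pi))$, since it is nonzero modulo the maximal ideal of $R$. Filtering $U^\pm$ by height, we deduce that $u\mapsto\gamma_x^{-1}u^{-1}\gamma_xu$ is a bijection of $U^\pm(R((\pi)))$.

Choose a section $\varsigma$ of the orbit map $\prod_xU^\pm(F_x)\to\prod_x\Sigma^\pm_{\mu_x}$ with $\varsigma(y)=1$. Let $y'\in Y^\pm(R)$ deform $y$, and let $v_x\in U^\pm(R[[\pi]])$ deform $1$. There are unique elements $u_x\in U^\pm(R((\pi)))$, deforming $1$, such that
$$u_x^{-1}\gamma_xu_x=\varsigma(y')_x\,\gamma_x\,v_x .$$
Regluing the torsor by the $u_x$ produces an $R$-point of $\Mt$ lying over $y'$.

Let the root coordinates of the $v_x$ range over polynomials in $\pi$ of sufficiently large bounded degree. Together with $B_0$, they form the formal affine space $\ab^{a_\pm}$, and the construction defines $\sigma^\pm$. A first order variation of $v_x$ maps to its class in $H^0(\mathcal Q)$, and the two signs together span this space. The directions of $B_0$ span the other two summands.
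\end{proof}

\begin{thm}\label{toral}
Suppose that $b(\la)>1$. At a toral point, $\cK_\la$ is impure if and only if $H^0(X,\kt'\otimes\Omega)\neq0$.
\end{thm}
\begin{proof}
If this space vanishes, the point is transversal. Otherwise, take the chart of Proposition \ref{chart} with $c=\dim\Ob(m)\geq1$. Since $T_m(M/Y)=T_m(V/Y)$, Lemmas \ref{span} and \ref{gysin} show that $\gys$ is not invertible near $m$. The morphism $V\to Y\times\ab^c$ is smooth at the transversal points, and these are dense in $M$ by Theorem \ref{main}. So $i^*\cP[-c]$ is not the intersection complex on any neighbourhood of $m$.
\end{proof}

\subsection{End of the proof of Theorem \ref{B}}\label{endB}
(1) Let $m\in\Mb^\heartsuit$ and $\xi\in\Ob(m)$. Let $X'\to X$ be the possibly ramified Galois cover, with group $\Theta\subset W$, that splits the connected generic centralizer of $\phi$. On $X'$, $\xi$ becomes a $\Theta$-equivariant rational section of $\kt\otimes\Omega|_{X'}$, where $\Omega|_{X'}$ is the pullback of $\Omega$. This section is regular, because its invariant polynomials are.

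If $g=0$, it vanishes for degree reasons. If $g=1$, it is a constant in $\kt^\Theta=X_*(\bT)^\Theta\otimes k$, and this space is zero at an anisotropic point. In both cases $m$ is transversal.

(2) Take $E$ trivial and $\phi\in\bT(k)$ regular. This is a toral point of $\Mb$, because $0\leq\la_x$ for all $x$. Its obstruction space is $\kt\otimes H^0(X,\Omega)\neq0$, and Theorem \ref{toral} applies.

(3) Let $w$ be a Coxeter element. It has a lift $\dot w$ to the normalizer of $\bT$ of finite order $q$ prime to the characteristic. Choose a connected cyclic \'etale cover $X'\to X$ of degree $q$, with generator $\tau$. Twisting by $\tau\mapsto\dot w$ gives a $G$-torsor $E$ and a maximal torus $T'\subset G_E$. This torus is anisotropic, since $w$ fixes no nonzero coweight. Its rational sections are the rational maps $\phi:X'\dashrightarrow\bT$ with $\phi\circ\tau=w\phi$.

Fix $x\in X$ and $x'\in X'$ above it. Choose a rational function $\psi$ on $X'$ whose divisor restricts to $a([x']-[\tau x'])$ on the fibre of $x$, for some $a\geq1$. Over $\overline{\mathbb F}_p$ every divisor class of degree zero is torsion, so we may then take this to be the whole divisor of $\psi$. For a coweight $\eta$, put
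$$\phi=\prod_{j=0}^{q-1}(w^{-j}\eta)(\psi\circ\tau^j).$$
This is a rational section of $T'$, with valuation $a(1-w^{-1})\eta$ at $x'$. As $1-w^{-1}$ is injective, we can choose $\eta$ so that this valuation is a regular coweight. Then $\phi$ is generically regular.

Let $\mu$ be the type of $\phi$. Over $\overline{\mathbb F}_p$ it is supported at $x$. For every $\la\geq\mu$, the pair $(E,\phi)$ is an anisotropic toral point of $\Mb$. By \eqref{obtoral} its obstruction space is nonzero when $g\geq2$, and Theorem \ref{toral} applies. \qed

\medskip
If $G$ is simply connected, all but finitely many dominant coweights dominate a given one, because the inverse of the Cartan matrix has positive entries. This gives the consequence stated after Theorem \ref{B}.

\section{Moving divisors}\label{moving}

Let $\nu\neq0$ be the highest weight of $\varrho$. We use the following description of the perverse sheaf $\cK_{e,\varrho}$ of \cite{FN}. Its restriction to the fibre over $D=\sum e_x[x]\in X^{(e)}$ is, up to the shift $[e]$, the sheaf attached to $\boxtimes_x\Sym^{e_x}\varrho$ by the Satake equivalence. So it is a sum of sheaves $IC_{\Hb}[e]$, with $\la_x=\nu$ whenever $e_x=1$. Put $\cK'=\Delta^*[-d]\cK_{e,\varrho}$. The variant with $\Delta^!$ that appears in \cite{Fr} is Verdier dual to this one, up to a shift.

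\subsection{Perversity}
The argument of Corollary \ref{easy} uses only the smoothness of $\Bun_G$ and the perversity of the sheaf being restricted. Hence $\cK'\in\pD^{\geq0}$.

Consider the $s$-dimensional stratum of $X^{(e)}$ formed by the divisors with $s$ distinct points. Such a divisor has at least $2s-e$ simple points. Every $\la$ occurring over it therefore satisfies $|\la|\geq e-2(e-s)$. If $e\geq2\eps\kappa+g$, this gives $b(\la)\geq-(e-s)$, so $\cK_\la\in\pD^{\leq e-s}$ by Lemma \ref{deduce}. In each fibre over the stratum, $\mathcal H^a(\cK')$ is thus supported in dimension at most $-(a+e)+(e-s)=-a-s$. Over the whole stratum it is supported in dimension at most $-a$. So $\cK'$ is perverse.

\subsection{Impurity}
We work over the space $B\subset X^e$ of distinct points, and take $e$ so large that $b(\la)>1$ for $\la=\nu\sum_j[x_j]$. Consider the open substack of points that lie in $\cm_\la^{tr}$ in their fibre. It is smooth, and $\cK'$ is a shifted constant sheaf on it. The estimates of Lemma \ref{deduce}, applied in each fibre, show that it is dense and that $\cK'$ has no nonzero quotient supported on its complement.

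Suppose that $\cK'$ is semisimple on a chart of finite type. It is then the intersection complex of that chart. By generic base change \cite{De}, its restriction to a general fibre of any projection of $B$ is again a shifted intersection complex. In each case below, we contradict this using a finite type family of toral points.

In cases (1) and (2) of Theorem \ref{C}, we exhibit a toral point with $\Ob\neq0$ and with $\phi$ holomorphic on all of $X$. Since $\varrho$ has the weight zero, this point lies in every fibre over $B$, and Theorem \ref{toral} gives the contradiction. For (1), take the point of \S\ref{endB}(2). For (2), let $\zeta$ be a primitive $n$-th root of unity. In $PGL_n$, the regular element $\mathrm{diag}(1,\zeta,\dots,\zeta^{n-1})$ commutes with the cyclic permutation matrix. Twisting by a connected cyclic \'etale cover of degree $n$ gives an anisotropic toral point, and $\Ob\neq0$ by \eqref{obtoral}.

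For (3), write $X$ as $v^2=t\,P(t)$ with $\deg P=2g$. Adjoining $\omega=\sqrt t$ defines a connected \'etale double cover $X'\to X$. Let $E$ be the direct image of a line bundle on $X'$, chosen so that $\det E$ is trivial. The torus $T'$ of functions of norm one acts on $E$. For general $a\in k$, put
$$\phi=\frac{\omega-a}{\omega+a},\qquad\text{so that}\qquad\mathrm{Tr}\,\phi=2\,\frac{t+a^2}{t-a^2}.$$
This has type $\nu([x_1]+[x_2])$, where $x_1,x_2$ are the points above $t=a^2$. Together with arbitrary further points $x_3,\dots,x_e$, it defines an anisotropic toral point $m$ with $\dim\Ob(m)=g-1$.

These points meet the general fibre of the projection that forgets $x_2$. Let $M'$ be a chart at $m$ of such a fibre, with level structures, and let $M\subset M'$ be the locus where $x_2$ is fixed too. A local coordinate near $x_2$ trivializes the family of Schubert varieties. The proof of Proposition \ref{chart} then presents $M'$ as the zero locus of $c'$ functions in a scheme $V'$ smooth over $Y$, with $T_m(M'/Y)=T_m(V'/Y)$. Comparing with the equations of $M$ gives an exact sequence
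$$0\to T_m(M/Y)\to T_m(M'/Y)\to T_{x_2}X\to\Ob(m)^*\to k^{c'}\to0 .$$

We claim that the map $T_m(M'/Y)\to T_{x_2}X$ is zero. Otherwise there is a first order deformation that moves $x_2$ and has constant image in $Y$. Along it $\phi$ stays holomorphic at $x_3,\dots,x_e$. The derivative of $\mathrm{Tr}\,\phi$ is then a section of $\co_X(x_1+2x_2)$ with a double pole at $x_2$. This is impossible, because $h^0(\co_X(x_1+2x_2))=2=h^0(\co_X(x_1+x_2))$.

Hence $T_m(M/Y)=T_m(V'/Y)$ and $c'=g-2\geq1$. Lemma \ref{gysin} applies to $M'\subset V'$, with the morphisms $\sigma^\pm$ of Lemma \ref{span}. So the restriction of $\cK'$ to $M'$ is not a shifted intersection complex. This completes the proof of Theorem \ref{C}. \qed

\section*{Appendix: An estimate of Beilinson and Drinfeld}

For split groups in characteristic zero and $g\geq2$, the following is due to Beilinson and Drinfeld \cite[\S2.10]{BD}. We adapt the argument by Jacobson--Morozov parabolics to our setting.

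\begin{thm}\label{verygood}
Let $G$ have simple fibres. The stack $\mathcal L$ of pairs $(E,\psi)$ with $\psi\in H^0(X,\kg_E)$ has dimension at most $\kappa$. Consequently, the locus of $\Bun_G$ where $h^0(\kg_E)=a$ has dimension at most $\kappa-a$.
\end{thm}
\begin{proof}
Let $A=\Aut(\bG)$. The morphism $\Bun_G\to\Bun_A$ is \'etale, so we may work with $A$-torsors. The invariants of $\psi$ are constant on $X$, which gives a morphism $\mathcal L\to\kg/\!/A$.

Consider its fibre over the class of a semisimple element $s$. The connected centralizer of $s$ is a Levi subgroup $L$. The semisimple part of $\psi$ reduces $E$ to the stabilizer $A_s$. The nilpotent part $\psi_n$ lies generically in one of the finitely many nilpotent orbits $A_s\cdot e\subset\kl$.

Let $\kl=\bigoplus\kl_j$ be the grading given by a cocharacter associated with $e$, and let $P\subset L$ be the corresponding parabolic. Since the characteristic is very good, we have the following facts \cite[\S5]{Ja}:
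\begin{itemize}
\item the filtration $\kl_{\geq j}$ depends only on $e$, and the orbit $P\cdot e$ is dense in $\kl_{\geq2}$;
\item $\ad e:\kl_{\geq0}\to\kl_{\geq2}$ is surjective, and $\ad e:\kl_{-1}\to\kl_1$ is bijective;
\item $\dim\kl_0+\dim\kl_1=\dim Z_L(e)$.
\end{itemize}
Let $P'=P\cdot A_{s,e}$, a group with neutral component $P$. Over a dense open subset of $X$, the section $\psi_n$ defines a reduction of $E$ to $P'$. It extends to $X$ because $A_s/P'$ is proper.

Our fibre is therefore covered by finitely many stacks, each classifying a $P'$-torsor together with a section of $\kl_{\geq2,E}$ that lies generically in the dense orbit. The deformation complex $\kl_{\geq0,E}\to\kl_{\geq2,E}$ is generically surjective, so its $\mathbb H^2$ vanishes. Each of these stacks is thus smooth, of dimension
$$-\chi(\kl_{0,E})-\chi(\kl_{1,E})=(g-1)\dim Z_L(e)-\deg\kl_{0,E}-\deg\kl_{1,E}.$$
Here $\kl_{0,E}$ is self-dual, so it has degree zero. The generic isomorphism $\ad\psi_n:\kl_{1,E}^*=\kl_{-1,E}\to\kl_{1,E}$ shows that $\deg\kl_{1,E}\geq0$.

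The classes $s$ with a given $L$ form a family of dimension $\dim Z(L)\leq r$. Hence
$$\dim\mathcal L\leq\max_{L,e}\big(\dim Z(L)+(g-1)\dim Z_L(e)\big).$$
If $g\geq2$, this is at most $(g-1)\dim\bG$, because $\dim Z(L)\leq\dim\bG-\dim L$. If $g\leq1$, it is at most $gr$, because $\dim Z_L(e)\geq r$. The last assertion of the theorem follows, since the fibre of $\mathcal L\to\Bun_G$ at $E$ has dimension $h^0(\kg_E)$.
\end{proof}

\end{document}
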